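\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conjecture*}{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb F_2}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cS}{\mathcal S}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[Routing in the hypercube via periodic absorbers]{Routing in the hypercube via periodic absorbers: Szymanski's conjecture in large dimensions}
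\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for all sufficiently large $n$, every permutation of the vertices of the directed $n$-dimensional hypercube can be routed along arc-disjoint paths. This confirms a conjecture of Szymanski (1989) in all but finitely many dimensions; it was previously known for $n\le4$. Each of our paths consists of at most two geodesics, and one geodesic is known not to suffice. Since some permutations need every arc, the routing has to be exact. We cut each path at a random vertex, round the resulting fractional routing, and remove the rounding error with an absorber obtained by filling cycles in a torus.
\end{abstract}

\maketitle

\section{Introduction}

A network is called \emph{rearrangeable} if every one-to-one pattern of connections between its terminals can be realised by disjoint paths. The study of such networks began with telephone switching~\cite{Benes} and later became part of the theory of parallel computation~\cite{Leighton}, where the hypercube is one of the basic architectures.

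The \emph{directed hypercube} $Q_n$ has vertex set $\{0,1\}^n$ and two opposite arcs between any two vertices that differ in one coordinate. A \emph{routing} of a permutation $\pi$ of the vertices consists of a directed path from $x$ to $\pi(x)$ for every $x$. In 1989, Szymanski~\cite{Szy} conjectured that the hypercube is rearrangeable.

\begin{conjecture*}
For every $n$, every permutation of $\{0,1\}^n$ has a routing in $Q_n$ by arc-disjoint paths.
\end{conjecture*}

In this paper, we prove the conjecture for all large $n$. Section~\ref{sec:history} reviews earlier work, Section~\ref{sec:results} states the result, Section~\ref{sec:strategy} outlines the proof, and Section~\ref{sec:open} lists some remaining questions.

\subsection{Permutation routing in the hypercube}\label{sec:history}

Szymanski verified the conjecture for $n\le3$ and suggested that shortest paths should always suffice. Lubiw~\cite{Lub} refuted this stronger statement in dimension $5$. Baudon, Fertin and Havel~\cite{BFH} settled the case $n=4$ by computer. They also showed that a natural strengthening, which would allow induction on $n$, fails for every $n\ge3$.

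For general $n$, the known results relax the capacity of the arcs. Shen, Hu and Liang~\cite{SHL} constructed routings of total length at most $n2^n$ that use each arc at most twice. Gu and Tamaki~\cite{GT} split every permutation into two partial permutations, each with an arc-disjoint routing. Choi and Somani~\cite{CS} showed that the hypercube becomes rearrangeable when the arcs of one direction are doubled.

The conjecture leaves no such room. The antipodal permutation needs all $n2^n$ arcs. More generally, in direction $j$, the capacity exceeds the unavoidable traffic only by the number of vertices $x$ with $x_j=\pi(x)_j$. This number may be positive but tiny in every direction, so a proof must in effect decompose the hypercube into paths with prescribed ends.

\subsection{Main results}\label{sec:results}

A \emph{geodesic} is a directed path that changes each coordinate at most once.

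\begin{thm}\label{thm:main}
There is $n_0$ such that, for every $n\ge n_0$, every permutation of $\{0,1\}^n$ has a routing in $Q_n$ by arc-disjoint paths, each of which is a concatenation of at most two geodesics.
\end{thm}

A geodesic never leaves a subcube containing its ends, so Lubiw's example shows that two cannot be replaced by one. By K\H{o}nig's edge-colouring theorem, Theorem~\ref{thm:main} extends to general requests.

\begin{cor}
Let $n\ge n_0$. Any multiset of ordered pairs of vertices in which each vertex is a source at most $d$ times and a target at most $d$ times can be routed in $Q_n$ with at most $d$ paths on each arc.
\end{cor}

Taking $d$ copies of the antipodal permutation shows that this is optimal for every $d$.

\begin{remark}
The value of $n_0$ given by the proof is very large, and the conjecture remains open for $5\le n<n_0$.
\end{remark}

\subsection{Proof strategy}\label{sec:strategy}

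We call the pair $(x,\pi(x))$ a \emph{packet}.

\step{Two typical halves.}
Send each packet through a uniformly random midpoint. Whatever $\pi$ is, each half of the journey then has a translation-invariant law, and the two halves together ask for exactly the available capacity. Random midpoints were introduced by Valiant and Brebner~\cite{VB}. In a setting with no spare capacity, Cohen Antonir, Lichev and Zhukovskii~\cite{CLZ} obtain every permutation as a product of two typical ones in order to build spanning linking systems in random graphs. Here the invariance allows us to prepare the hypercube once, independently of $\pi$, and periodically with respect to a linear code of polynomial index.

\step{The absorber.}
We set aside a sparse periodic set of arcs, the \emph{reserve}. We then construct short paths, called \emph{tasks}, which can be rerouted to avoid whatever part of the reserve is eventually used, provided that this part is evenly spread. The construction views $Q_n$ as the $1$-skeleton of the torus $(\mathbb R/2\mathbb Z)^n$. The error to be removed is a null-homologous cycle. We fill it by squares from a fixed sparse family and implement each square by a gadget with two states. This follows the absorbing method~\cite{RRS}. Passing from a signed solution to a true one, and preparing one structure for all leftovers in a fixed sparse set, are ideas from design theory~\cite{BKLO,DP,Kee}.

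\step{Carrying the tasks.}
Every task must be traversed by exactly one packet. We concatenate tasks into longer \emph{tiles} and group parallel copies of a tile into \emph{stations}. A station can serve slightly more packets than it has tiles, because the surplus can use the reserve. It is therefore enough to control the number of packets at each station approximately.

A packet spends most of its journey on tiles, selected in the manner of the R\"odl nibble~\cite{Rodl}, and the rest in the reserve. Its steps come in batches that can be performed in any order. We fix these orders by repeated refinement, as in the scheduling theorem of Leighton, Maggs and Rao~\cite{LMR}. The recent solution of the Koml\'os conjecture~\cite{GFL} keeps the total error of the refinement bounded by an absolute constant.

\subsection{Further challenges}\label{sec:open}

The main remaining problem is to prove the conjecture for every $n$, which seems to require a different argument. One may also ask for a symmetric version: is every permutation of $\{0,1\}^n$ a product of transpositions along distinct edges of the cube? A positive answer would imply the conjecture.

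\subsection{Organisation}

Section~\ref{sec:prelim} collects notation and tools. We construct the reserve in Section~\ref{sec:reserve}, the absorber in Section~\ref{sec:absorber}, and the tiles in Section~\ref{sec:tiles}. The permutation first appears in Section~\ref{sec:plans}, where we plan the journeys of the packets. Section~\ref{sec:proof} completes the proof.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Let $V=\F^n$ and $N=2^n$. The elements of $[n]$ are \emph{directions}, and we identify a set of directions with its indicator vector. The arc $(v,j)$ goes from $v$ to $v+j$. The \emph{support} of a geodesic is its set of directions, and a \emph{digon} is a pair of opposite arcs.

We use the absolute constants
\[
k=1000,\qquad M=10^4,\qquad m=2^{M+1},
\]
and further constants satisfying
\[
1/n\ll1/H\ll1/L\ll\theta\ll1/r\ll\eta\ll1.
\]
Here each parameter is small enough in terms of those to its right, $H,L,r$ are integers, and $1/\theta,1/\eta$ are powers of $2$. Set
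\[
K=4\lceil4\log_2L\rceil,\qquad \eps=2^{-K/4}\le L^{-4}.
\]
Implied constants are absolute unless a subscript shows a dependence. A quantity is \emph{negligible} if it is $n^{-\omega(1)}$.

\subsection{Probabilistic lemmas}

We use the inequalities of Chernoff and McDiarmid freely, as well as the following standard form of the Lov\'asz Local Lemma; see~\cite{AS}.

\begin{lemma}\label{lem:LLL}
Consider finitely many events, each determined by at most $t$ of a family of independent variables. If, for each variable, the events involving it have total probability at most $1/(4t)$, then with positive probability none of the events occurs.
\end{lemma}

\begin{lemma}\label{lem:greedy}
Let $G$ be a loopless multigraph of maximum degree at most $\Delta$, and let $Z$ be a finite abelian group with $|Z|>\Delta$. Suppose that each edge $aa'$ forbids one value of $t_a-t_{a'}$. Then there are random elements $t_a\in Z$ that respect all constraints and are each uniformly distributed. Moreover, there are independent variables on the vertices such that $t_a$ is determined by those within distance $\Delta$ of $a$.
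\end{lemma}

\begin{proof}
Colour $G$ properly with $\Delta+1$ colours. Treat the colour classes in order, choosing each $t_a$ uniformly among the values still allowed. The joint law is invariant under adding the same element to all $t_a$.
\end{proof}

\subsection{Rounding}

The Koml\'os conjecture was proved by Guo, Fang and Lu~\cite{GFL}; see also the elementary proof of Karingula and Lovett~\cite{KL}.

\begin{theorem}[\cite{GFL}]\label{thm:Komlos}
Every finite family of real vectors of Euclidean norm at most $1$ has a signed sum of maximum norm less than $3\sqrt{2\pi}$.
\end{theorem}

We need the following consequence, obtained by the halving argument of Lov\'asz, Spencer and Vesztergombi~\cite{LSV}.

\begin{lemma}\label{lem:round}
Let $Z_1,\dots,Z_t$ be finitely supported random vectors with $\|Z_i\|_2\le\sigma$. Then there are values $z_i$ in their supports with $\|\sum_i(z_i-\bE Z_i)\|_\infty\le16\sigma$.
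\end{lemma}

\begin{proof}
At an arbitrarily small cost, assume that each $Z_i$ is uniform on a multiset of size $2^a$. Pair up the elements of each multiset and apply Theorem~\ref{thm:Komlos} to the differences of all the pairs. The signs select one element from each pair, and passing to the selected elements changes the sum of the means by at most $2^{-a}\cdot6\sqrt{2\pi}\,\sigma$ in each coordinate. Iterate, and note that $6\sqrt{2\pi}<16$.
\end{proof}

\subsection{Chains and squares}

A \emph{chain} is a real function on the arcs. A walk, which may traverse arcs backwards, defines a chain in which backward traversals count as $-1$. A chain is a \emph{cycle} if inflow equals outflow at every vertex. A cycle is \emph{null} if its values on the arcs of each direction sum to zero. For $i<j$, the \emph{square} $(v;i,j)$ has boundary
\[
\partial(v;i,j)=(v,i)+(v+i,j)-(v,j)-(v+j,i).
\]

\begin{lemma}\label{lem:chains}
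Let $\mu$ be a positive integer.
\begin{enumerate}[label=\normalfont(\roman*)]
\item A null closed walk of length $l$ is the boundary of a sum of $O(l^2)$ signed squares in the smallest subcube containing it.
\item An integer cycle $E$ with $\|E\|_\infty\le\mu$ is an integer combination of boundaries of squares and of digons, with coefficients of absolute value at most $4n\mu$.
\item An integer function on $V$ with sum zero and maximum norm at most $\mu$ is the net inflow of an integer chain of maximum norm at most $2\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), lift the walk to a closed walk in $\mathbb Z^n$ and sort its steps by direction using adjacent transpositions. Each transposition changes the chain by the boundary of a signed square, and the sorted walk gives the zero chain.

For (ii), let $E_0,E_1$ be the restrictions of $E$ to the two facets orthogonal to direction $n$. Their sum is a cycle in $Q_{n-1}$. By the integrality of circulations, $(E_0+E_1)/2$ can be rounded to an integer cycle $E_0'$. Both $E_0'$ and $E_1'=E_0+E_1-E_0'$ have maximum norm at most $\mu$. Adding boundaries of squares that contain direction $n$, with coefficients $\pm(E_0-E_0')$, we make the restrictions equal to $E_0'$ and $E_1'$. The part in direction $n$ is then a cycle by itself, so it is a combination of digons, with coefficients at most $\mu+4(n-1)\mu$. Apply induction to each facet.

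The same induction proves (iii): split the sum of the two restrictions into two integer functions, each with sum zero and maximum norm at most $\mu$.
\end{proof}

\subsection{The period}

Let $d=\lceil2\log_2\ln n\rceil$ and $\Psi=(\F^d)^{m+1}$. A \emph{label} is a non-zero vector in one of the $m+1$ factors, so there are $b=(m+1)(2^d-1)=\Theta(\ln^2n)$ labels. Partition $[n]$ into \emph{blocks} of size $b$ or $b-1$, at most $b$ of them of the latter size. Give the directions $j$ in each block distinct labels $\psi(j)$, and extend $\psi$ linearly to $V$.

Choose disjoint sets of directions $J',J_0,J_1,\dots,J_{100}$ as follows. Each of $J'$ and $J_0$ is a union of blocks of size $b$ and has $(1/3+o(1))n$ elements. The others have size $2^s$, where $n/8<100\cdot2^s\le n/4$. For $a\in[100]$, let $\phi_a\colon V\to\F^s$ be a linear map that sends $J_a$ bijectively onto $\F^s$ and vanishes on all other directions. Put
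\[
\phi=(\phi_1,\dots,\phi_{100}),\qquad\Gamma=\ker\phi\cap\ker\psi,\qquad q=|V/\Gamma|=2^{100s}|\Psi|=n^{100+o(1)}.
\]
The words \emph{coset}, \emph{orbit} and \emph{periodic} refer to translations by $\Gamma$. Choices in periodic constructions are made once per orbit. There are $q$ orbits of arcs in each direction. A periodic set of arcs is \emph{$\alpha$-sparse} if all its in- and out-degrees are at most $\alpha n$ and it has at most $\alpha q$ orbits in each direction.

A \emph{mixer} is a random sequence of directions with the following independent entries. First take a uniform element of each of $J_1,\dots,J_{100}$. Then, for each factor of $\Psi$, choose a uniform vector in it and, unless the vector is zero, take a uniform direction of $J_0$ with this label. A mixer has length $O(1)$, contains a given direction with probability $O(1/n)$, and its sum lies in a uniformly random coset.

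Let $z$ be the sum of a sequence generated in the same way, except that all entries from $J_0$ are taken from one uniformly random block of $J_0$. The same three properties hold, and $z$ takes at most $qn$ values. Define a smoothing operator on chains by
\[
(TE)(v,j)=\bE\,E(v+z,j).
\]
Thus $(TE)(v,j)$ is an average which gives total weight $1/q$ to each orbit in direction $j$. Call a chain \emph{level} if it is constant on the arcs of each direction. Then $T$ sends periodic chains to level chains.

Given vertices $x_1,\dots,x_t$, a \emph{target} $y$, and independent mixers $W_1,\dots,W_t$, the associated \emph{fan} has $t$ paths. The $i$-th starts at $x_i$ and crosses $W_i$, then the directions of $x_i+y$, and then $W_{i+1},\dots,W_{i-1}$ in cyclic order. All paths end at the same vertex, the \emph{tip}. Suppose that no direction occurs in two mixers, or both in a mixer and in some $x_i+y$. Then, whenever two paths are about to cross the same direction, some mixer has been crossed completely by one of them and not at all by the other.

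\begin{lemma}\label{lem:load}
Consider random arcs $(a_i+w_i,j_i)$, where the vertices $a_i$ are fixed and each coset contains at most $D$ of them. If the pairs $(w_i,j_i)$ have a common law and $\bP(j_i=j)\le p$ for all $j$, then each orbit contains at most $Dp$ of these arcs in expectation.
\end{lemma}

\begin{proof}
Fix an orbit in direction $j$. For each $w$, at most $D$ of the arcs $(a_i+w,j)$ lie in it. Multiply by the probability of $(w,j)$ and sum over $w$.
\end{proof}

\section{The reserve: highways and bundles}\label{sec:reserve}

The reserve has three parts. The first can carry a single geodesic with almost any support, the second provides short connections of capacity $M$, and the third will give access to the tiles.

\subsection{Highways}

Let $\chi(v)\in\F^r$ be obtained by adding the first $r$ coordinates of the $m+1$ components of $\psi(v)$. The values of $\chi$ divide the directions into $2^r$ \emph{classes}, each of size $(1+o(1))2^{-r}n$. A set of directions is \emph{rich} if it contains at least $h=h(r)$ directions of each class, where $h$ is given by the next lemma.

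\begin{lemma}\label{lem:highways}
There are $2k+2$ disjoint periodic sets of arcs, called \emph{highways}, with the following properties. Each is $2\eta^2$-sparse, is a union of digons, and has at least $\eta^2q/2$ orbits in each direction. For every vertex $v$ and rich set $A$, each highway contains a geodesic from $v$ with support $A$ whose order of directions depends only on $A$ and $\chi(v)$.
\end{lemma}

\begin{proof}
Colour the edges and loops of the complete graph on $\F^r$ independently with $\eta^{-2}$ colours. Give $(v,j)$ the colour of $\{\chi(v),\chi(v+j)\}$, and keep $2k+2$ colours. Since $r$ is large, we may assume that the bounds on degrees and orbits hold and that each colour forms a connected spanning graph on $\F^r$. We may also assume that each colour contains a triangle with differences $a,a',a+a'$ for all distinct non-zero $a,a'$.

In a fixed colour, take a walk of length $O_r(1)$ from $\chi(v)$ to $\chi(v+A)$ through all vertices. Compare the number of its edges of each non-zero difference with the number of directions of $A$ in the corresponding class. The vector of parity discrepancies belongs to the Hamming code, which is generated by its words of weight three. So inserting $O_r(1)$ triangles makes all parities agree. If $h$ is large, we can then insert loops, and edges traversed back and forth, until the numbers agree for every class. Assign the directions of $A$ to the steps of this walk according to their classes.
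\end{proof}

We call the geodesic in the lemma the \emph{route} of $(v,A)$ in that highway. We name the highways $X_1,\dots,X_k$, $X_1',\dots,X_k'$, $X^*$ and $X^0$.

\subsection{Bundles}

A \emph{bundle} at $v$ with support $A$ consists of $M$ arc-disjoint geodesics from $v$ to $v+A$. A \emph{shape} is a set of $m$ or $m+1$ labels. A \emph{chunk} is a subset of a block whose labels form a shape.

\begin{lemma}\label{lem:bundles}
For each shape $\Lambda$ there is a set $\Omega_\Lambda\subseteq\Psi$ of density at least $\eta^2b^{1-|\Lambda|}$, invariant under adding the sum of $\Lambda$, such that the following holds. For every chunk $A$ of shape $\Lambda$ and every $v$ with $\psi(v)\in\Omega_\Lambda$, there is a bundle at $v$ with support $A$. These bundles form a periodic family, and are disjoint from each other and from the highways. The union $R_0$ of all the bundles and highways is $(\eta/2)$-sparse.
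\end{lemma}

\begin{proof}
Let $y$ be the sum of $\Lambda$. As $\Lambda$ consists of at least $2^{M+1}$ distinct vectors, it contains labels $a_1,\dots,a_M$ that are linearly independent modulo $y$. The $i$-th path of a bundle crosses the direction labelled $a_i$, then those with labels outside $\{a_1,\dots,a_M\}$ in a fixed order, and then those labelled $a_{i+1},\dots,a_{i-1}$. Different paths cross any given direction at vertices whose $\psi$-values are distinct modulo $y$.

Call $(\psi(v),\psi(j))$ the \emph{type} of the arc $(v,j)$. For each shape, choose $\lceil\eta^2b^{1-|\Lambda|}|\Psi|\rceil$ independent uniform elements $\omega\in\Psi$ and put $\omega$ and $\omega+y$ in $\Omega_\Lambda$. The rounding is harmless because $|\Psi|=\Theta(b^{m+1})$. The bundles arising from one choice occupy $O(1)$ distinct types, each with a uniform first coordinate. If no type is occupied twice, then an arc determines its chunk, its position in the bundle and the initial vertex, so all bundles are disjoint.

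A given type is occupied $O(\eta^2)$ times in expectation, and a given occupied type belongs to a highway with probability $O(\eta^2)$. Give each occupied type an independent tag from a set of size $\lfloor\eta b/4\rfloor$. Forbid repeated types, types in highways, and pairs of types with the same tag whose tails, or whose heads, have the same $\psi$-value. The forbidden events involving one choice have total probability $O(\eta)$, so Lemma~\ref{lem:LLL} applies. The tags bound the in- and out-degrees in the union of the bundles by $\eta n/3$. This union has $O(\eta^2q)$ orbits in each direction.
\end{proof}

\subsection{Connectors and switches}

Split $J'$ into almost equal sets $J_1',\dots,J_K'$, and let $\phi'\colon V\to\F^K$ record the parities on these sets. We define two random objects, up to translation by $\Gamma$.

\begin{itemize}
\item A \emph{connector} from a coset $\sigma$ to a coset $\sigma'$ starts in $\sigma$ and crosses
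\[
W_0,\ j_1,\ W_1,\ j_2,\ \dots,\ j_g,\ W_g,\ W_{g+1},\qquad g=3h2^r.
\]
Here the $W_i$ are mixers, each $j_i$ is uniform in a prescribed class, and each class is prescribed $3h$ times. We sample everything independently and condition on ending in $\sigma'$.
\item An \emph{$i$-switch} at $\sigma$ is a fan of $M$ paths with a common initial vertex in $\sigma$, whose middle part consists of a uniform direction of $J_i'$ followed by a further mixer $W_0$. We condition on the tip lying in $\sigma$.
\end{itemize}

Such an object is \emph{proper} if all sampled directions are distinct and all its arcs lie in distinct orbits. A proper $i$-switch is a bundle whose support $A$ belongs to $\Gamma$, and $\phi'(A)$ is the $i$-th unit vector.

Since a mixer has a uniform coset, the conditioning does not affect the joint law of the variables that remain after any one mixer is omitted. In particular, every arc of these objects has its unconditioned law when read from the start of its path or, if it lies in the last mixer, from the end.

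\begin{lemma}\label{lem:Y}
There is a $(\theta/4)$-sparse periodic set $Y$ of arcs, disjoint from $R_0$, such that every random connector and every random switch is proper and contained in $Y$ with probability $\Omega_\theta(1)$.
\end{lemma}

\begin{proof}
Each object is proper with probability $1-o(1)$. Indeed, repeated directions are unlikely. When two paths of a switch cross the same direction, their positions differ by the sum of some but not all of its mixers, which lies in a uniform coset.

An arc from a mixer lies in $R_0$ with probability $O(\eta)$ by the bound on degrees. The same holds for an arc immediately following a mixer, by the bound on orbits. So a switch avoids $R_0$ with probability $1-O(\eta)$. For a connector, expose the pairs $(W_{i-1},j_i)$ in turn, and then the last two mixers. Each stage avoids $R_0$ with conditional probability at least $1/2$. Thus each object is proper and avoids $R_0$ with probability $\Omega_r(1)$.

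Put each orbit outside $R_0$ in $Y$ independently with probability $\theta/8$. For a fixed object, the probability in the statement is a function of $Y$ with mean $\Omega_\theta(1)$. Changing the status of an orbit $e$ changes it by at most the probability $p_e$ that the object uses $e$. We have $p_e=O_r(K/n)$ and $\sum_ep_e=O_r(1)$. McDiarmid's inequality and a union bound over $O(q^2)$ objects give the result, and sparsity follows from Chernoff's bound.
\end{proof}

The \emph{reserve} is the $\eta$-sparse set $R=R_0\cup Y$. Fix also a periodic union of digons $U_0\subseteq X^0$ with exactly $\theta q$ orbits in each direction.

\section{An absorber via fillings of cycles}\label{sec:absorber}

Call an integer chain $E$ \emph{admissible} if it is a null cycle supported on $R$ with $\|E\|_\infty\le1$ and $\|TE\|_\infty\le n^{-15}$. This section is devoted to the following statement.

\begin{proposition}\label{prop:absorber}
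The arcs outside $U_0$ can be partitioned into a periodic family of geodesics of length $O(1)$, called \emph{tasks}, with the following properties.
\begin{enumerate}[label=\normalfont(A\arabic*)]
\item\label{A1} At most two orbits of tasks start in a given coset and use a given direction. At most $q/\sqrt n$ orbits of tasks use two given directions.
\item\label{A2} If $U\subseteq R$ and $\one_{U_0}-\one_U$ is admissible, then the tasks can be replaced by geodesics with the same ends that are arc-disjoint and avoid $U$.
\end{enumerate}
\end{proposition}

We first find a small family of squares that fills all admissible chains, with no regard for congestion. We then remove the congestion in an abstract complex, and finally realise this complex by paths in $Q_n$.

\subsection{A small family of squares}

\begin{lemma}\label{lem:fill}
There is a periodic multiset $\cS$ of squares such that every admissible chain is the boundary of a $\{0,\pm1\}$-combination of members of $\cS$. A given direction occurs in $O(\eta q)$ orbits of $\cS$, and two given directions occur together in $O(q/n)$ orbits.
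\end{lemma}

\begin{proof}
Let $E$ be admissible, and let $V^*$ be the set of vertices at which at most two of the maps $\phi_a$ are non-zero.

\step{Step 1: moving the cycle into $V^*$.}
The \emph{leaders} of $v$ are the directions $\iota_a(v)\in J_a$ with $\phi_a(\iota_a(v))=\phi_a(v)$, for $a\in[100]$. Let $\gamma(v)$ be the path from $v$ that crosses them in order, and let $c(v)\in\ker\phi$ be its end. For an arc $e=(v,j)$, define a walk $c(e)$ from $c(v)$ to $c(v+j)$. If $j\in J_a$ with $a\in[100]$, it goes backwards in direction $\iota_a(v)$, and then forwards in directions $j$ and $\iota_a(v+j)$. Otherwise it is the arc $(c(v),j)$.

The closed walk $e+\gamma(v+j)-c(e)-\gamma(v)$ is null. By Lemma~\ref{lem:chains}(i), it bounds a sum $\Sigma_e$ of $O(1)$ signed squares. As $E$ is a cycle,
\begin{equation}\label{eq:c}
E-c(E)=\partial\sum_{e\in R}E(e)\Sigma_e.
\end{equation}
Similarly, for each square $f$, the null closed walk $c(\partial f)$ bounds a sum $c(f)$ of $O(1)$ signed squares inside $V^*$. We put the squares of $\Sigma_e$ in $\cS$ for all $e\in R$.

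\step{Step 2: smoothing.}
The difference between a cycle and its translate in direction $i$ is the boundary of the prism over it, which has one square for each of its arcs not in direction $i$. Apply this to the entries of the random sequence defining $T$, one after another, and take expectations. We obtain a real combination $\Phi$ of squares with $E-TE=\partial\Phi$.

The same construction with the unsigned set $R$ in place of $E$ gives a periodic majorant $\Phi^+\ge|\Phi|$ that does not depend on $E$. It gives weight $O(1/n)$ to each square, total weight $O(\eta n)$ to the squares through a vertex, and total weight $O(\eta q)$ to the orbits with a given direction. Let $\Phi^{++}$ be the image of $\Phi^+$ under $c$, ignoring signs, and add $\lceil\Phi^{++}(f)\rceil$ copies of each square $f$ to $\cS$. Rounding up adds only $O(qn^{-96})$ orbits, since all these squares lie in $V^*$.

Let us count the squares added so far. They arise from arcs of $R$, with weight $1$, and from squares, with weight $\Phi^+$. Each such cell gives $O(1)$ squares, whose directions are directions of the cell or leaders of its vertices. A given direction is a leader in $O(q/n)$ cosets, so it occurs in $O(\eta q)$ orbits in total.

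Now prescribe two distinct values for two of these directions or leaders. Only an $O(n^{-2})$ fraction of all arcs, or of all squares, comply. This is immediate unless both are leaders in the same $J_a$. In that case we have prescribed $\phi_a$ at one vertex of the cell, and a non-zero value of $\phi_a$ on a direction of the cell or on the sum of its two directions. Each condition costs a factor $O(1/n)$. Hence two given directions occur together in $O(q/n)$ orbits.

By~\eqref{eq:c}, it remains to fill the integer null cycle
\[
E_1=c(E)-\partial\lfloor c(\Phi)\rfloor=c(TE)+\partial\big(c(\Phi)-\lfloor c(\Phi)\rfloor\big),
\]
which lives on $V^*$. The map $c$ on vertices is at most $n^{100}$-to-one, and an arc of $c(e)$ determines the image of an end of $e$ up to $O(1)$ choices. So an arc lies on $O(n^{101})$ walks $c(e)$, and $\|E_1\|_\infty\le\mu:=n^{87}$.

\step{Step 3: filling the remainder.}
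Choose a set $F$ of $100s$ directions whose images under $\phi$ form a basis. Let $g(v)$ be the unique vertex of $\ker\phi$ in $v+\langle F\rangle$. This identifies $\ker\phi$ with the vertex set of the cube $Q'$ obtained by contracting the directions in $F$. Each fibre of $g$ contains at most $n^2$ vertices of $V^*$. For $e=(v,j)$, let $g(e)$ be the geodesic from $g(v)$ to $g(v+j)$ with directions in increasing order. It has length $O(\ln n)$.

A closed walk of length $O(\ln n)$ through a vertex $y\in\ker\phi$ becomes null after subtracting $O(\ln n)$ signed digons at $y$. It is then filled by $O(\ln^2n)$ squares. We apply this to three families of closed walks.
\begin{enumerate}[(1)]
\item For each arc $e$ inside $V^*$, the walk formed by $e$, $g(e)$ and the increasing geodesics from the ends of $e$ to their images. These replace $E_1$ by $g(E_1)$ and some digons.
\item The images under $g$ of the boundaries of squares and of the digons of $Q'$. The projection of $E_1$ to $Q'$ has maximum norm at most $n^2\mu$. By Lemma~\ref{lem:chains}(ii), $g(E_1)$ is a combination of these walks with coefficients at most $4n^3\mu$.
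\item For each arc $e$ of $Q'$ and each direction of $Q_n$, the null walk expressing the difference of the digons in that direction at the two ends of $g(e)$.
\end{enumerate}
After (1) and (2), what remains is a combination of digons at vertices of $\ker\phi$ with coefficients at most $n^5\mu$. The coefficients in each direction sum to zero because $E_1$ is null. By Lemma~\ref{lem:chains}(iii) in $Q'$, the remainder is a combination of the walks in (3) with coefficients at most $2n^5\mu$.

Add $2n^5\mu$ copies of the filling of each of these walks to $\cS$. There are $O(n^3)$ walks for each vertex of $\ker\phi$, and $\ker\phi$ consists of $O(qn^{-100})$ cosets. So we have added only $O(qn^{-4})$ orbits.
\end{proof}

\subsection{Reducing the degrees}

A \emph{template} is a $2$-dimensional cell complex with a free action of $\Gamma$ and an equivariant map to $Q_n$ of the following kind. Each edge is mapped to an arc or a vertex. Each face has two, three or four sides, and is mapped bijectively onto a square, or into a single arc. The complex contains $(V,R)$ as a subgraph, on which the map is the identity; the vertices of this subgraph are \emph{real}. The \emph{degree} of a vertex is the number of face corners at it, and the directions of a face are those of its image.

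\begin{lemma}\label{lem:template}
There is a template with the following properties.
\begin{enumerate}[label=\normalfont(T\arabic*)]
\item\label{T1} Every admissible chain is the boundary of an integer combination of faces with coefficients $O(1)$, and every arc of $R$ lies on a face.
\item\label{T2} There are $O(\eta nq)$ orbits of faces, $O(\eta q)$ of them with a given direction and $O(q/n)$ with two given directions. Real vertices have degree $O(\eta n)$.
\item\label{T3} All other vertices have degree $O(n^{0.1})$, and every edge lies on $O(1)$ faces.
\end{enumerate}
\end{lemma}

\begin{proof}
Attach the squares of $\cS$ to a second copy of $Q_n$. Join each real vertex to its copy by an edge, and each arc of $R$ to its copy by a quadrilateral. This template satisfies \ref{T1} and \ref{T2}, and its degrees are at most $n^{102}$.

We use the existence, on any number of vertices, of a multigraph of bounded degree in which every set of at most half of the vertices is left by at least as many edges as it has elements; see~\cite{HLW}. By the max-flow min-cut theorem, integer demands with sum zero and absolute value at most $B$ can be met in such an expander by an integer flow of at most $B$ per edge.

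Let $p=\lfloor n^{0.01}\rfloor$, and consider the following operation.
\begin{itemize}
\item Replace each non-real vertex $v$ with $\deg(v)\ge n^{0.1}$ by a complete graph on $p$ vertices, called hubs. Attach $\lceil\deg(v)/p^3\rceil$ faces to each triangle of this graph. Every corner at $v$ moves to a uniformly random hub.
\item Give each old face its own copy of each of its sides. An arc of $R$ is kept as one more copy of itself.
\item Place an expander on the copies of each old edge. For each edge of this expander, add a face bounded by the two copies and by the edges between their corresponding ends, where these ends differ.
\end{itemize}

The numbers in \ref{T2} grow by a constant factor. The faces added in the last step define a multigraph of bounded degree on the corners at each split vertex $v$. Decomposing it into matchings and applying Chernoff's bound, we may assume that each edge between hubs of $v$ lies on $O(\deg(v)/p^2)$ of these faces, and that each hub has degree $O(\deg(v)/p)$.

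We check that \ref{T1} is preserved. Suppose that $E=\partial\Phi$ in the old template. In the new one, $\partial\Phi-E$ has bounded coefficients, whose sum over the copies of each old edge is zero. Flows in the expanders cancel these coefficients. What remains is a cycle on the hubs of each split vertex $v$, with coefficients $O(\deg(v)/p^2)$.

Fill this cycle by the average of its cones over all $p$ hubs, which gives each triangle a coefficient $O(\deg(v)/p^3)$. Round the coefficients down. The error is an integer cycle with coefficients at most $p$, and we fill it by its cone over one hub. Since $p\le\deg(v)/p^3$, the total coefficient of a triangle can be shared among its faces so that each receives $O(1)$.

If $\Delta$ is the largest degree of a non-real vertex, the operation replaces it by $O(\max\{\Delta/p,n^{0.1}\})$. After $O(1)$ rounds, we have $\Delta=O(n^{0.1})$. One more round, in which no vertex is split, leaves every edge on $O(1)$ faces.
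\end{proof}

\subsection{Proof of Proposition~\ref{prop:absorber}}

Take the template from Lemma~\ref{lem:template}, discarding edges that lie on no face. Let $B=O(1)$ be an integer bounding the coefficients in \ref{T1}, and replace each face by $2B$ copies. Then an edge $e$ lies on an even number $2t_e$ of faces. For every admissible $E$, the faces can be oriented so that
\begin{equation}\label{eq:orient}
t_e+E(e)\text{ faces traverse $e$ forwards and }t_e-E(e)\text{ backwards.}
\end{equation}
Here an edge mapped to an arc is oriented like that arc, and $E(e)=0$ for $e\notin R$.

\step{Placing the vertices.}
Real vertices stay where they are. Place every other vertex at its image plus an \emph{offset}, which is a mixer conditioned to avoid the $O(n^{0.1})$ directions of the incident faces. For a face $f$, let $D_f$ consist of its directions and those in the offsets of its vertices.

By \ref{T2}, \ref{T3} and concentration, we can fix the offsets so that each coset receives $O(\eta n)$ orbits of corners, a given direction lies in $D_f$ for $O(\eta q)$ orbits, and two given directions do so for $O(q/n)$ orbits. From now on we identify vertices of the template with their positions.

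The vertices of $f$ have the form $o_f+P$ with $P\subseteq D_f$, where $o_f$ is the initial vertex of the image of $f$. We order the vertices $o_f+P$, $P\subseteq[n]$, by inclusion. The join of the two ends of an edge is the same for all faces containing it: it is the image of the head plus the union of the two offsets.

\step{The gadgets.}
Using independent mixers, construct the following paths.
\begin{itemize}
\item For each edge $e$, a fan whose target is the join of its ends, with $t_e$ paths from each end, and one more from the head if $e\in R\setminus U_0$.
\item For each face, a fan with one path from the tip of each of its sides, whose target is the join of these tips.
\item For each corner, and for the tail of each arc of $R\setminus U_0$, a \emph{lead-in} path that crosses a mixer and ends at that vertex.
\end{itemize}
The task of a corner runs from the start of its lead-in to the tip of its face. The task of an arc $e\in R\setminus U_0$ runs from the start of its lead-in to the tip of $e$.

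\begin{claim}\label{claim:gadgets}
The mixers can be chosen so that the following hold. For each face $f$, the mixers chosen for $f$, its sides and its corners are disjoint from each other and from $D_f$. All new paths are arc-disjoint and avoid $R$. No two orbits of new tasks start in the same coset and share a direction, and at most $q/\sqrt n$ of them use two given directions.
\end{claim}

\begin{proof}
Give each orbit of tasks a uniform tag from a set of size $\lfloor q/\sqrt n\rfloor$. We forbid the following events:
\begin{enumerate}[(a)]
\item a repeated direction as in the first assertion;
\item a new arc in $R$;
\item two of the sampled arcs in the same orbit;
\item two tasks that start in the same coset and share a direction;
\item two tasks that share a tag and two directions.
\end{enumerate}
Each path or task depends on $O(1)$ mixers, and each mixer affects $O(1)$ paths and tasks. By Lemma~\ref{lem:LLL}, it suffices to show that the events concerning one arc, task or face have total probability $O(\eta)$. For (a), the probability is $O(1/n)$.

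Consider an arc in a lead-in, or in the first mixer of a path of a fan. Given its tail (its head, for a lead-in), each direction has probability $O(1/n)$. So it lies in $R$ with probability $O(\eta)$. Each coset contains $O(\eta n)$ orbits of corners, and tips lie in uniform cosets. Hence, by Lemma~\ref{lem:load}, each orbit contains $O(\eta)$ such arcs in expectation.

Every other new arc has a tail whose coset is uniform and independent of its direction. A given direction occurs on $O(\eta q)$ such arcs in expectation, so the same two bounds hold. This settles (b), and it settles (c) for pairs of arcs that depend on disjoint sets of mixers.

An arc belongs to $O(1)$ other pairs, and each of these collides with probability $O(1/n)$. Within one fan, this follows from the property noted before Lemma~\ref{lem:load}. Otherwise, one of the two arcs belongs to a fan or lead-in whose mixers do not affect the other, and we condition on all other mixers.

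By the same two cases, the expected number of tasks that start in a given coset and use a given direction is $O(\eta)$. The expected number that use two given directions is $O(q/n)$. Lead-ins and tags of different tasks are independent, so (d) contributes $O(\eta)$ and (e) contributes $O(n^{-1/2})$.
\end{proof}

\step{Routing the tasks.}
Let $E=\one_{U_0}-\one_U$ be admissible, and orient the faces as in~\eqref{eq:orient}. The task of a corner follows its lead-in, continues to the tip of the side that leaves this corner, and then follows the fan of its face.

The number of tasks that must get from the tail of $e$ to its tip is
\[
t_e+E(e)+\one_{R\setminus U_0}(e)=t_e+\one_{R\setminus U}(e).
\]
If $e\in R\setminus U$, send one of them along the arc $e$ itself. Now $t_e$ tasks are at the tail and $t_e+\one_{R\setminus U_0}(e)$ are at the head, and the fan of $e$ has exactly one path for each of them.

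After its lead-in, each task increases in the order defined above, so it is a geodesic. The tasks are arc-disjoint and use exactly the new paths and $R\setminus U$. For $U=U_0$, take a periodic orientation with $B$ copies of each face in each sense. Finally, make every arc that lies neither in $R$ nor on a new path a task of its own. This gives the required partition, and \ref{A1} and \ref{A2} follow.\qed

\section{From tasks to tiles}\label{sec:tiles}

Reaching a task costs some arcs of the reserve. To make this cost small, we first concatenate the tasks.

\begin{lemma}\label{lem:tiles}
The tasks can be concatenated into a periodic family of geodesics of length at most $L$, called \emph{tiles}, with each task in exactly one tile. Each coset contains the start or end of $O(n/L)$ orbits of tiles, and at most $3q/\sqrt n$ orbits use two given directions.
\end{lemma}

\begin{proof}
The orbits of tasks form a directed multigraph on $V/\Gamma$. It is Eulerian because $U_0$ is a union of digons, and its out-degrees are at most $n$. Let $C$ bound the length of a task, and put $L'=\lfloor L/C\rfloor$. Divide the orbits randomly into $L'$ layers. We may assume that, at each coset, the in- and out-degrees of all layers differ by at most $n^{2/3}$.

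We add the layers in order. At each coset, take in turn the tiles that end there with a task from the previous layer. As long as at least $n^{0.9}$ outgoing tasks of the current layer are unused, extend the tile by a uniformly random unused one that shares no direction with it. By \ref{A1}, at most $2L$ tasks are excluded. Unused tasks start new tiles. Thus at most $n/L'+O(Ln^{0.9})$ tiles start, and as many end, at each coset.

At most $Lq$ extensions are applied to tiles containing a direction $i$. Each adds a direction $j$ with conditional probability at most $3n^{-0.9}$, by \ref{A1}. Chernoff's bound and the second part of \ref{A1} now give the bound for pairs.
\end{proof}

Each direction is used by exactly $(1-\theta)q$ orbits of tiles. So an orbit shares a direction with fewer than $Lq$ others. The Hajnal--Szemer\'edi theorem~\cite{HS} states that a graph of maximum degree less than $t$ has a proper $t$-colouring whose classes differ in size by at most one. We may therefore partition the orbits into $L^3q$ \emph{menus}, each consisting of between $n/(2L^4)$ and $O(n/L^4)$ orbits with disjoint supports. Assign $L^3$ menus to each coset, and call this coset the \emph{home} of their tiles.

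We equip each orbit $w$ with an $i$-switch at its home for every $i\in[K]$, a connector from its home to its start, and a connector from its end to its home. The first connector, the tile and the second connector form the \emph{main line} of $w$. Let $\tau(w)$ be the set of all directions in the main line and the switches.

\begin{lemma}\label{lem:equip}
The switches and connectors can be chosen so that the following hold.
\begin{enumerate}[label=\normalfont(E\arabic*)]
\item\label{E1} They are proper, lie in $Y$, and use distinct orbits of arcs. For each $w$, the supports of the switches, the connectors and the tile are disjoint. In particular, $\tau(w)\in\Gamma$ and $|\tau(w)|\le2L$.
\item\label{E2} Within a menu, the sets $\tau(w)$ are disjoint. Each direction lies in between $(1-\theta)q$ and $(1-3\theta/4)q$ of all these sets, and each pair of directions lies in $o(q)$ of them.
\item\label{E3} Each $w$ has a \emph{bypass}, which is a geodesic in $X^*$ with the same ends as its main line. Each orbit of arcs is used by the bypasses of at most $L^2$ orbits $w$.
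\end{enumerate}
\end{lemma}

\begin{proof}
Sample all switches and connectors independently, each conditioned to be proper and to lie in $Y$. By Lemma~\ref{lem:Y}, this increases the probability of an event concerning boundedly many of them by a factor $O_\theta(1)$.

Split the directions $j_1,\dots,j_g$ of the first connector into three rich sets $I_1,I_2,I_3$ by a fixed rule. The bypass is the concatenation of three routes in $X^*$. The first has support $W_0\cup I_1$, the last has support $W_1\cup I_3$, and the middle one crosses all other directions of the main line.

Each orbit of arcs is used by $O_\theta(1)$ bypasses in expectation. For the first and last routes, this follows from Lemma~\ref{lem:load}, applied separately for each value of $\chi$ on the home. For the middle route, ignore the conditioning on $Y$. Then $W_0$ is a mixer independent of the support of this route, because we may omit $W_1$. So the route starts in a uniform coset independent of its support. Given that it uses direction $j$, it uses a specified orbit in that direction with probability at most $2^r/q$. Finally, $O_r(q)$ main lines use $j$ in expectation.

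Give each $w$ two uniform tags, from sets of sizes $L^2$ and $\lfloor qn^{-1/4}\rfloor$, and treat all choices for $w$ as one variable. We list the forbidden events with their total probability for one $w$.
\begin{itemize}
\item A direction repeats within the equipment and the tile of $w$: $o(1)$.
\item Two tiles use the same orbit of $Y$: $O_\theta(K^3/L)$. Indeed, $w$ uses $O_r(K)$ orbits, and by Lemmas~\ref{lem:load} and~\ref{lem:tiles}, each orbit is used $O_\theta(K^2/L)$ times in expectation.
\item Two sets in one menu intersect: $O(n/L^4)\cdot2L\cdot O_\theta(K^2/n)=O_\theta(K^2/L^3)$.
\item Two bypasses share an orbit of arcs and the first tag: $O_\theta(1/L)$.
\item Two sets $\tau(w)$ share two directions and the second tag: $o(1)$. Indeed, $O_L(q/\sqrt n)$ sets contain a given pair in expectation.
\end{itemize}
As $K=O(\ln L)$, Lemma~\ref{lem:LLL} applies. The upper bound for single directions in \ref{E2} holds because $Y$ is $(\theta/4)$-sparse.
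\end{proof}

\section{Planning the journeys: a fractional solution and its rounding}\label{sec:plans}

A packet will move in four ways.
\begin{itemize}
\item A \emph{chunk step} $(v,A)$ follows a bundle from Lemma~\ref{lem:bundles}.
\item A \emph{tile step} $(v,w)$, where $v$ lies in the home of the orbit $w$, leads from $v$ to $v+\tau(w)$.
\item A \emph{link} $(v,A)$, where $A$ is rich, follows one of its $k$ routes in $X_1,\dots,X_k$.
\item A \emph{detour} $(v,A)$, where $A$ is rich, follows one of its $k$ routes in $X_1',\dots,X_k'$.
\end{itemize}
If $A_1,\dots,A_K$ are the supports of the switches of $w$, the $2^K$ tile steps $(v',w)$ with $v'\in v+\langle A_1,\dots,A_K\rangle$ form a \emph{station}.

The \emph{cost} of a move is a chain supported on $R$. For a chunk step, link or detour, it is the average of the available paths. For a tile step, it is the expectation of the following random geodesic. Choose a uniform set $I\subseteq[K]$. Cross the switches indexed by $I$ in increasing order, then the bypass, and then the other switches in decreasing order, always using a uniform path of each switch.

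A \emph{batch} at $v$ is either a set of orbits of tiles with disjoint sets $\tau(w)$ whose home contains $v$, or a set of chunks of one shape $\Lambda$ with $\psi(v)\in\Omega_\Lambda$. The corresponding steps can be performed in any order, since $\tau(w)\in\Gamma$ and $\Omega_\Lambda$ is invariant under the sum of $\Lambda$. The \emph{load} of a batch on a step is the probability that the step is used when the order is uniformly random. Loads on stations and the cost of a batch are defined by linearity.

An \emph{itinerary} from $x$ with support $S$ is either the detour $(x,S)$, or a sequence of consecutive links and batches starting at $x$ whose supports partition $S$. A \emph{plan} for the packet $x$ consists of a midpoint $u$ and itineraries from $x$ to $u$ and from $u$ to $\pi(x)$. Two packets \emph{clash} if some route of a link or detour of one shares an arc with some route of a link or detour of the other.

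\begin{proposition}\label{prop:plans}
For every permutation $\pi$, the packets have plans in which every batch is a single step and the following hold.
\begin{enumerate}[label=\normalfont(P\arabic*)]
\item\label{P1} Every step has total load at most $3000$, and every station has total load between $2^K$ and $(1+\eps)2^K$.
\item\label{P2} Every packet clashes with fewer than $k$ others.
\item\label{P3} If $Z$ is the total cost, then $TZ$ is within $n^{-17}$ of a level chain in the maximum norm.
\item\label{P4} Each direction $j$ is crossed $N-2d_j$ times in total, where $d_j$ is an integer with $0\le d_j\le n^{-19}N$.
\end{enumerate}
\end{proposition}

\subsection{A random itinerary}

Set $\ell=\lceil\log_2n\rceil$ and $\lambda=(1+\eps/2)L^3/(2H)$. Our itineraries have $\nu$ links, with a \emph{stop} between any two consecutive ones. The first $H$ stops are used for tiles, and each shape is allotted $b^{m+2}$ further stops. Thus $\nu=(\ln n)^{O(1)}$.

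\begin{algorithm}\label{alg}
The input is a vertex $x$ and a set $S\subseteq[n]$.
\begin{enumerate}[label=(\arabic*)]
\item Choose disjoint sets $B_1,\dots,B_\nu$, putting each direction independently in each $B_t$ with probability $b/n$. The $t$-th link has support $S\cap B_t$. Each direction of $S$ outside these sets is \emph{protected} with probability $\theta/4$ and is otherwise \emph{free}. Put $p_0(j)=p_0=\frac12(1-\theta/4)(1-\nu b/n)$ for all $j$.
\item At stop $t\le H$, choose uniformly one of the menus of the current coset. An orbit $w$ in it is \emph{active} if $p_{t-1}(j)\ge\theta/5$ for all $j\in\tau(w)$. If $w$ is active and all directions of $\tau(w)$ are free, select it with probability
\[
\lambda\Big/\prod_{j\in\tau(w)}p_{t-1}(j)\le\lambda(5/\theta)^{2L}\le1.
\]
The directions in the selected sets cease to be free. If at least $\ell$ orbits are selected, perform them as a batch; otherwise the batch is \emph{abandoned}. Put $p_t(j)=p_{t-1}(j)-\lambda$ if $j\in\tau(w)$ for an active $w$, and $p_t(j)=p_{t-1}(j)$ otherwise.
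\item The \emph{remainder} consists of the directions of $S$ that lie in no link and in no performed batch. In each block, partition the remainder uniformly at random into chunks, between $1$ and $m$ of which have size $m+1$.
\item For each shape $\Lambda$, perform all chunks of this shape as a batch at the first of its stops $v$ with $\psi(v)\in\Omega_\Lambda$.
\item Cut every batch, by a fixed rule, into consecutive batches of size between $\ell$ and $2\ell$.
\end{enumerate}
The algorithm \emph{fails} in any of the following cases.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Some $B_t$ has more than $2b$ elements, has fewer than $2^{-r-1}b$ in some class, or does not generate $V/\Gamma$.
\item\label{F2} Some $S\cap B_t$ is not rich.
\item\label{F3} Some block has fewer than $\theta b/10$ protected directions.
\item\label{F4} Some shape has fewer than $\ell$ chunks, or has no suitable stop.
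\end{enumerate}
On failure, the output is the detour $(x,S)$ if $S$ is rich, and is empty otherwise.
\end{algorithm}

\begin{lemma}\label{lem:ideal}
Run Algorithm~\ref{alg} from every vertex, each time with a uniformly random set $S$. Each run fails with negligible probability. The expected total load is $\frac12(1+\eps/2\pm\eps/8)$ on every tile step and at most $1/2$ on every chunk step. In expectation, an arc lies on at most $n^{-1+o(1)}$ routes of links and on a negligible number of routes of detours.
\end{lemma}

\begin{proof}
The algorithm commutes with translations by $\Gamma$. So the expected total load on an object is $q$ times the expected load that one run from a uniform vertex puts on its orbit. We analyse such a run, noting that $q$ times a negligible quantity is negligible.

A non-zero linear functional on $V/\Gamma$ equals $1$ on the sum of a mixer with probability $1/2$, and hence on $\Omega(n)$ directions. So $B_t$ fails to generate $V/\Gamma$ with probability at most $qe^{-\Omega(b)}$. As $b=\Theta(\ln^2n)$, Chernoff's bound shows that \ref{F1}--\ref{F3} have negligible probability.

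When every $B_t$ generates $V/\Gamma$, the supports of the links have independent uniform cosets, conditionally on the sets $B_t$ and on all information about the other directions. Up to negligible errors, we may therefore treat the cosets of the stops as independent, uniform, and independent of the initial states of the directions. In particular, the $H$ menus are independent and uniform.

For a given shape, $\Omega_\theta(n/b)$ blocks typically contain a protected chunk of this shape, and each such chunk is chosen with probability at least $b^{-m-1}$. Each stop of the shape is suitable with probability at least $\eta^2b^{-m}$. Hence \ref{F4} also has negligible probability.

\step{Links and detours.}
A tile batch preserves the coset, and the rule for a chunk batch permutes the cosets. So each link starts in a uniform coset independent of its support. Its route in a given highway uses a given orbit with probability at most $2^rb/(nq)$. Summing over the $\nu$ links proves the bound for links. The bound for detours follows from the failure probability.

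\step{Tile steps.}
Note that the numbers $p_t(j)$ depend only on the menus. The \emph{state} of a direction is free, protected, or neither.

\begin{claim}\label{claim:tree}
Fix $t\le H$ and a set $A$ of at most $4L$ directions. With probability $1-o(1)$, the first $t$ menus have the following property. Conditionally on them, the states of the directions $j\in A$ after stop $t$ are independent, and $j$ is free with probability $p_t(j)$.
\end{claim}

\begin{proof}
Put $A_t=A$, and obtain $A_{i-1}$ from $A_i$ by adding the sets $\tau(w)$ of menu $i$ that meet it. All $A_i$ have size $O_H(1)$, and $A_i$ is independent of menu $i$. By \ref{E2}, with probability $1-o(1)$, no set of menu $i$ contains two elements of $A_i$ for any $i$.

In this case we prove the assertion for $A_i$ after stop $i$ by induction on $i$. The states of different elements of $A_i$ depend on disjoint parts of $A_{i-1}$ and on different coins. Each relevant active orbit is selected with probability exactly $\lambda$, which gives the recursion for $p_i(j)$.
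\end{proof}

Let $n_j$ be the number of the $H$ menus that cover direction $j$. By \ref{E2}, it is binomial with
\[
\theta/4-\eps\le p_0-\lambda\,\bE n_j\le3\theta/8.
\]
Put $\zeta=e^{-\sqrt H}$. Since $H$ is large, with probability at least $1-\zeta$,
\begin{equation}\label{eq:regular}
\theta/5\le p_0-\lambda n_j\le\theta/2,
\end{equation}
and this remains true after conditioning on any one menu. An orbit in a chosen menu is active if~\eqref{eq:regular} holds for all $j\in\tau(w)$.

Condition on menu $t$. Each of its orbits is inactive with probability at most $2L\zeta$, so with probability at least $1-4L\zeta$, at least half of them are active. By Claim~\ref{claim:tree} applied to the sets $\tau(w)\cup\tau(w')$, the number of selected orbits differs from $\lambda$ times the number of active ones by a variable with second moment $o(n^2)$. Menus have size $\Omega_L(n)$, so the batch is abandoned with probability at most $4L\zeta+o(1)$.

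Consequently each orbit in the menu is performed with probability $\lambda\pm7L\zeta$. The expected total load on a tile step is thus
\[
q\cdot\frac{H}{L^3q}\,(\lambda\pm7L\zeta)=\tfrac12(1+\eps/2\pm\eps/8).
\]

\step{Chunk steps.}
Fix a chunk $A$. Outside an event of probability $O(HL\zeta)$, no batch is abandoned, all orbits $w$ in the chosen menus with $\tau(w)\cap A\ne\varnothing$ are active, and~\eqref{eq:regular} holds on $A$. By Claim~\ref{claim:tree}, $A$ lies in the remainder with probability at most
\[
(\theta/2+\theta/8)^{|A|}+O(HL\zeta)\le\theta^{|A|}.
\]
Unless \ref{F3} occurs, it is then chosen as a chunk with probability $O((\theta b)^{1-|A|})$. Its step starts in a coset that is uniform among those with $\psi$-value in $\Omega_\Lambda$, where $\Lambda$ is its shape. Dividing by the density of $\Omega_\Lambda$, we get an expected total load of $O(\theta/\eta^2)\le1/2$.
\end{proof}

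\subsection{Choosing the midpoints}

Fix $\pi$. Say that a packet $x$ is \emph{idle} in direction $j$ if $x_j=\pi(x)_j$. The number of such packets is even. If the midpoint is $u=x+S$, an idle packet crosses $j$ twice when $j\in S$, and not at all otherwise. Every other packet crosses $j$ once. So \ref{P4} asks that $j\in S$ for at most, and almost exactly, half of the idle packets.

Initially all packets are \emph{ordinary}. While some direction has at least one but fewer than $n^{50}$ ordinary idle packets, declare these packets \emph{special}. At most $n^{51}$ packets become special.

\step{Special packets.}
For each $j$, pair up the special packets that are idle in direction $j$. One may be left over, but only if there are ordinary idle packets. A fair coin decides which member of each pair has $j\in S$, and independent fair coins decide all other coordinates for the special packets.

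Each set $S$ is then uniform, and three given packets have the same midpoint with probability at most $2^{-n}$. By Lemma~\ref{lem:ideal} and Markov's inequality, we can fix an outcome in which no three special packets share a midpoint, and each of their halves has a rich support of size at least $n/3$ and a negligible probability of failure in Algorithm~\ref{alg}.

\step{Ordinary packets.}
Put each $j$ in $S$ independently, with probability $1/2-n^{-20}$ if the packet is idle in direction $j$ and with probability $1/2$ otherwise. Condition on the supports of both halves being rich.

\medskip
Finally, for every packet, run Algorithm~\ref{alg} on both halves with independent auxiliary randomness. This defines a random plan for each packet.

\begin{lemma}\label{lem:fractional}
For these random plans, the expected total load is $1+\eps/2\pm\eps/6$ on every tile step and at most $2$ on every chunk step. In expectation, an arc lies on at most $n^{-1+o(1)}$ routes of links and on a negligible number of routes of detours. The image under $T$ of the expected total cost is within $n^{-18}$ of a level chain.
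\end{lemma}

\begin{proof}
First give every packet a uniformly random midpoint. Then the first halves and the second halves each have the expectations described in Lemma~\ref{lem:ideal}. The expected total cost is periodic and has maximum norm $O_L(1)$, and its image under $T$ is level. We estimate the effect of our three modifications. Say that an itinerary \emph{visits} the vertices on the routes of its links and the initial vertices of the steps on which it has positive load.

\step{The special packets.}
Fix a half from $x$ with support $S$, where $|S|\ge n/3$. If it visits $x+P$ between the end of its first link and the start of its last, then $S\cap B_1\subseteq P$ and $S\cap B_\nu\subseteq S\setminus P$. One of these events has probability at most $(1-b/n)^{n/6}$, which is negligible. So the special packets contribute negligibly to all steps and intermediate links, both with uniform midpoints and with the fixed ones.

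The first link can use the arc $(x+P,j)$ only if $P\cup\{j\}\subseteq B_1$, which has probability $(b/n)^{|P|+1}$. At most $\min\{3n^i,2n^{51}\}$ special halves start at distance $i$ from a given vertex. Summing over $i$, their first links contribute $n^{-1+o(1)}$ to each arc. Last links are symmetric. The total cost of the special packets has $\ell_1$-norm $O(n^{52})$, so it changes the image under $T$ by $O(n^{52}/q)$.

\step{The bias.}
The bias multiplies each probability by $1+O(n^{-19})$.

\step{The conditioning.}
Each packet has a non-rich half with negligible probability, so renormalising is harmless. We must also show that the discarded outcomes are not concentrated at one place. Detours have negligible total weight on every arc. It thus suffices to show, for uniform midpoints and every vertex $v$, that a negligible expected number of packets have one half that succeeds and visits $v$ while the other half is not rich.

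Suppose that the first half visits $v$ before its last link, that \ref{F1} does not occur, and that there has been no failure so far. This event is determined by $S\setminus B_\nu$ and the auxiliary randomness. An itinerary visits at most $n^5$ vertices, so by periodicity the event holds for at most $qn^5$ packets in expectation. Conditionally on the information above, the support of the second half is uniformly random inside $B_\nu$. Since $B_\nu$ has $\Omega_r(b)$ elements in each class, that support is rich except with negligible probability.

The same argument applies when the second half visits $v$ after its first link. Indeed, given $\pi(x)$, this part of the itinerary does not depend on the coordinates of $u$ in the set $B_1$ of the second half.

In the remaining cases, $u$ is within distance $2b$ of $v$. For each such $u$, the expected number of packets with midpoint $u$ and a non-rich half is $e^{-\Omega_r(n)}$, because $\pi$ is a bijection. There are only $n^{O(b)}$ choices of $u$.
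\end{proof}

\subsection{Proof of Proposition~\ref{prop:plans}}

For each $j$, divide the ordinary packets idle in direction $j$ into \emph{teams} of size between $n^{50}$ and $2n^{50}$. We round the random plans in three stages.

\step{Stage 1: polynomially many candidates.}
Associate with a plan the vector listing its loads on steps and stations, its cost, the indicator of the arcs on routes of its links and detours, and, for each team containing the packet, the indicator that $S$ contains the direction of the team. This vector has $\ell_1$-norm $O(n)$.

Apply Lemma~\ref{lem:round} to $n^{100}$ copies of the random plan of each packet. We obtain a list of $n^{100}$ \emph{candidates} for each packet. If every packet takes a uniform candidate, the expected total in each coordinate differs from its former value by at most $n^{-98}$.

Batches have size at most $2\ell$, so every non-zero entry of such a vector is at least $n^{-3}$. Hence a candidate has at most $n^5$ non-zero entries, and each coordinate that does not correspond to a team is non-zero for at most $n^{104}$ candidates.

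\step{Stage 2: one candidate for each packet.}
Let the packets choose uniform candidates independently. We forbid the following events.
\begin{enumerate}[(a)]
\item A step has load more than $2000$.
\item The load of a station differs from its mean by more than $\eps2^K/10$.
\item A packet clashes with at least $k$ others.
\item A coordinate of $TZ$ differs from its mean by more than $n^{-18}$.
\item In a team of size $z$ for direction $j$, the number of packets with $j\in S$ lies outside $[z/2-2n^{-20}z,\ z/2-1]$.
\end{enumerate}

Each event has probability at most $n^{-500}$. Indeed, a batch has load at most $1/\ell$ on any step. It loads at most one step of any station, since its sets $\tau(w)$ are disjoint. So a packet contributes at most $2/\ell$ in (a) and (b), and Chernoff's bound gives $2^{-1000\ell}$ and $2\exp(-\Omega(2^{K/2}\ell))$, respectively. Given the plan of one packet, the expected number of packets clashing with it is at most $n^{-0.9}$, so (c) has probability at most $n^{-0.9k}$. In (d), each packet contributes at most $2n/q$ and the mean is $O_L(1)$. Thus Chernoff's bound handles (d), and it also handles (e).

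A coordinate of $TZ$ involves at most $qn$ arcs. By the bounds in Stage~1, each event depends on at most $n^{210}$ packets, and each packet is involved in at most $n^{211}$ events. By Lemma~\ref{lem:LLL}, we can avoid all the events. This gives \ref{P2}. It also gives \ref{P4}, since exactly half of the special idle packets have $j\in S$, up to an error of $1/2$ that occurs only when direction $j$ has a team.

\step{Stage 3: ordering the batches.}
Associate with a batch the vector listing its loads on steps and stations, and $n^{30}$ times the image of its cost under $T$. For a batch of size $l$, the squares of its loads on steps sum to
\[
l\sum_{i=0}^{l-1}\binom{l-1}{i}\bigg(l\binom{l-1}{i}\bigg)^{-2}\le\frac3l.
\]
The same bound holds for stations. The last part of the vector has Euclidean norm at most $n^{31}/\sqrt q$. So the whole vector has squared norm at most $7/l$.

Split a batch of size $l\ge2$ into two consecutive batches, the first being a uniform subset of size $\lfloor l/2\rfloor$. The sum of their vectors has Euclidean norm at most $10/\sqrt l$, and its expectation is the vector of the original batch.

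For $t$ decreasing to $0$, use Lemma~\ref{lem:round} to split all batches with size in $(2^t,2^{t+1}]$ simultaneously. At the end, all batches are single steps, and each coordinate of the total has changed by at most
\[
160\sum_{t\ge0}2^{-t/2}<1000.
\]
Since $1000<\eps2^K/10$, Lemma~\ref{lem:fractional} and the bounds from Stage~2 give \ref{P1} and \ref{P3}. Midpoints, links and detours have not changed.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Take the plans from Proposition~\ref{prop:plans}. We turn their moves into paths by further random choices, so that every tile is traversed exactly once and everything else is arc-disjoint and lies in $R$.

\step{Links and detours.}
By \ref{P2}, Lemma~\ref{lem:greedy} applies to the graph of clashes with the group $\mathbb Z_k$. Each packet receives a uniform colour $i\in[k]$, and clashing packets receive different colours. The packet uses its routes in $X_i$ and $X_i'$. Its two halves cannot share an arc, since they cross any common direction from opposite sides.

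\step{Opening bypasses.}
Let $Z_0\subseteq\F^K$ be spanned by the first $3K/4$ unit vectors, so that $|Z_0|=\eps2^K$. We choose $t_w\in\F^K$ for each orbit $w$ of tiles, and call the copy of its bypass that starts at $v$ \emph{open} if $\phi'(v)\in t_w+Z_0$.

Different copies of one bypass are arc-disjoint. If the bypasses of $w$ and $w'$ use a common orbit of arcs, then their open copies meet in this orbit for only one value of $t_w-t_{w'}$ modulo $Z_0$. By \ref{E3}, each $w$ is subject to at most $2L^3<1/\eps$ such constraints. Apply Lemma~\ref{lem:greedy} in $\F^K/Z_0$ and lift the values uniformly and independently. Then each $t_w$ is uniform, and all open bypasses are arc-disjoint.

\step{Stations.}
We use the standard monotone routing on a butterfly~\cite{Leighton}. The map $\phi'$ identifies the $2^K$ initial vertices of a station with $\F^K$. We read its elements as integers, with coordinate $1$ least significant. Number the uses of the station $0,1,2,\dots$ in increasing order of their initial vertices.

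The \emph{slot} of use number $i$ is the vertex $(i\bmod2^K)+t_w$, where the addition is in $\F^K$. The packet first crosses, in increasing order, the switches needed to reach its slot. It then takes the main line if $i<2^K$ and the bypass otherwise. Finally, it crosses the remaining switches in decreasing order. By \ref{P1}, every main line is used exactly once, and only open bypasses are used, each at most once.

Consider the packets that are at a given vertex after dealing with switches $1,\dots,a$ on the way to their slots. Their initial vertices agree beyond coordinate $a$, so their numbers lie in an interval of length at most $3000\cdot2^a$. Their numbers are also congruent modulo $2^a$. Hence there are at most $3000$ of them. The same count applies on the way back, when switches $a,\dots,1$ remain to be dealt with. So every copy of a switch is used at most $6000\le M$ times.

\step{Bundles and padding.}
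By the previous paragraph and \ref{P1}, each switch and each bundle of a chunk has at most $M$ users. Assign distinct paths to them uniformly at random. Finally, for each direction $j$, choose $d_j$ distinct digons of $X^0$ in this direction uniformly at random. This is possible by \ref{P4}.

\medskip
Let $U\subseteq R$ consist of these digons and of all arcs used by the packets outside their tiles. No arc of $U$ has been used twice in this way. The tiles partition the complement of $U_0$. So the walks of the packets and the digons add up to the chain
\[
\one-\one_{U_0}+\one_U.
\]
This chain is a cycle, because $\pi$ is a permutation. By \ref{P4}, its values in each direction sum to $N$. Hence $E=\one_{U_0}-\one_U$ is a null cycle.

\begin{claim}
With positive probability, $E$ is admissible.
\end{claim}

\begin{proof}
Each packet has a uniform colour, and each use of a station has a uniform slot. At every slot, exactly one packet takes the main line instead of the bypass counted in its cost. So $\bE\one_U$ is the sum of the total cost $Z$, the expected chain of digons, and the sum of all copies of connectors minus all copies of bypasses. The last two terms are periodic. By \ref{P3}, $\bE\,T\one_U$ is within $n^{-17}$ of a level chain.

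A coordinate of $qT\one_U$ is a weighted count of the arcs in $U$. The weights lie in $[0,1]$, their sum on any orbit is at most $1$, and their total is $q$. We bound its fluctuations in two steps.

First consider its conditional expectation given the colours and the vectors $t_w$. The colour of a packet affects it by at most the weight of the routes of that packet. These weights are $O(n)$, and they sum to $O(q)$ by \ref{P2}. Each of the $O(qn)$ vectors $t_w$ affects it by $O_L(1)$. In both applications of Lemma~\ref{lem:greedy}, each independent variable affects $O_L(1)$ values, and each value depends on $O_L(1)$ variables. So the squares of the Lipschitz constants sum to $O_L(qn)$.

Second, given the colours and the vectors $t_w$, the choices in different bundles are independent. Bundles are disjoint and have $O(1)$ arcs each, so here the squares of the Lipschitz constants sum to $O(q)$. Chernoff's bound for sampling without replacement handles the digons.

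It follows that the coordinate differs from its mean by more than $n^2\sqrt q$ with probability at most $e^{-n^2}$. By a union bound over the $nN$ coordinates, with positive probability $T\one_U$ is within $2n^{-17}$ of a level chain. The same then holds for $TE$, as $U_0$ is periodic. The values of $TE$ in each direction sum to zero, so $\|TE\|_\infty\le4n^{-17}$.
\end{proof}

Fix such an outcome and reroute the tasks using \ref{A2}. Each task keeps its ends and its support, and the new tasks are disjoint from each other and from $U$. Discard the digons. Every packet now follows a geodesic from $x$ to its midpoint and a geodesic from there to $\pi(x)$, and all these geodesics are arc-disjoint. Leaving the first geodesic at its first vertex on the second, we obtain the required path.\qed

\begin{thebibliography}{99}

\bibitem{AS} N.~Alon and J.~H. Spencer, \emph{The probabilistic method}, 4th edition, Wiley, 2016.

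\bibitem{BKLO} B.~Barber, D.~K\"uhn, A.~Lo and D.~Osthus, Edge-decompositions of graphs with high minimum degree, \emph{Adv. Math.} 288 (2016), 337--385.

\bibitem{BFH} O.~Baudon, G.~Fertin and I.~Havel, Routing permutations and 2-1 routing requests in the hypercube, \emph{Discrete Appl. Math.} 113 (2001), 43--58.

\bibitem{Benes} V.~E. Bene\v{s}, \emph{Mathematical theory of connecting networks and telephone traffic}, Academic Press, 1965.

\bibitem{CS} S.~B. Choi and A.~K. Somani, Rearrangeable circuit-switched hypercube architectures for routing permutations, \emph{J. Parallel Distrib. Comput.} 19 (1993), 125--130.

\bibitem{CLZ} A.~Cohen Antonir, L.~Lichev and M.~Zhukovskii, Universality in random graphs via optimal linking systems: trees and beyond, arXiv preprint, 2026.

\bibitem{DP} M.~Delcourt and L.~Postle, Refined absorption: a new proof of the existence conjecture, arXiv preprint, 2024.

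\bibitem{GT} Q.-P. Gu and H.~Tamaki, Routing a permutation in the hypercube by two sets of edge disjoint paths, \emph{J. Parallel Distrib. Comput.} 44 (1997), 147--152.

\bibitem{GFL} S.~Guo, E.~X. Fang and J.~Lu, Vector balancing via directional total variation, arXiv:2609.11189, 2026.

\bibitem{HS} A.~Hajnal and E.~Szemer\'edi, Proof of a conjecture of P.~Erd\H{o}s, in \emph{Combinatorial theory and its applications II}, North-Holland, 1970, 601--623.

\bibitem{HLW} S.~Hoory, N.~Linial and A.~Wigderson, Expander graphs and their applications, \emph{Bull. Amer. Math. Soc.} 43 (2006), 439--561.

\bibitem{KL} S.~R. Karingula and S.~Lovett, An elementary proof of the Koml\'os conjecture, arXiv:2609.20979, 2026.

\bibitem{Kee} P.~Keevash, The existence of designs, arXiv:1401.3665, 2014.

\bibitem{Leighton} F.~T. Leighton, \emph{Introduction to parallel algorithms and architectures: arrays, trees, hypercubes}, Morgan Kaufmann, 1992.

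\bibitem{LMR} F.~T. Leighton, B.~M. Maggs and S.~B. Rao, Packet routing and job-shop scheduling in $O(\text{congestion}+\text{dilation})$ steps, \emph{Combinatorica} 14 (1994), 167--186.

\bibitem{LSV} L.~Lov\'asz, J.~Spencer and K.~Vesztergombi, Discrepancy of set-systems and matrices, \emph{European J. Combin.} 7 (1986), 151--160.

\bibitem{Lub} A.~Lubiw, Counterexample to a conjecture of Szymanski on hypercube routing, \emph{Inform. Process. Lett.} 35 (1990), 57--61.

\bibitem{Rodl} V.~R\"odl, On a packing and covering problem, \emph{European J. Combin.} 6 (1985), 69--78.

\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski and E.~Szemer\'edi, A Dirac-type theorem for 3-uniform hypergraphs, \emph{Combin. Probab. Comput.} 15 (2006), 229--251.

\bibitem{SHL} X.~Shen, Q.~Hu and W.~Liang, Realization of an arbitrary permutation on a hypercube, \emph{Inform. Process. Lett.} 51 (1994), 237--243.

\bibitem{Szy} T.~Szymanski, On the permutation capability of a circuit-switched hypercube, in \emph{Proceedings of the International Conference on Parallel Processing}, vol.~I, 1989, 103--110.

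\bibitem{VB} L.~G. Valiant and G.~J. Brebner, Universal schemes for parallel communication, in \emph{Proceedings of the 13th ACM Symposium on Theory of Computing}, 1981, 263--277.

\end{thebibliography}

\end{document}
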